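\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\title{Generic rigidity for quasi-symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Garren-Boozer conjecture says that a magnetohydrostatic field with an exact quasi-symmetry in a solid torus is axisymmetric. We prove it for generic profiles of pressure, current or rotational transform, throughout the torus for analytic fields and near the magnetic axis for smooth ones. The proof shows that the exceptions, if there are any, form a finite-dimensional family, profiles included.
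\end{abstract}

\maketitle

\section{Introduction}

A magnetic field is quasi-symmetric if its first-order guiding-centre motion has a continuous spatial symmetry, which need not be an isometry. The idea is due to \cite{Bo}, and it has guided stellarator design since \cite{NZ}.

Expanding about the magnetic axis, \cite{GB} found more equations than unknowns at third order. Their count led to the conjecture that a magnetohydrostatic (MHS) field which is quasi-symmetric in a toroidal volume must be axisymmetric. \cite{BKM} turned the problem into an overdetermined system of partial differential equations, asked whether it forces the symmetry to be a Killing field, and proposed to decide this by prolongation.

The question is delicate. Optimisation produces fields far from axisymmetry whose quasi-symmetry is extremely accurate \cite{LP}. Moreover, Grad's conjecture on the non-existence of non-symmetric toroidal equilibria has turned out to be false \cite{GLT,La}, so force balance alone does not provide the rigidity.

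Rigidity is known in special situations. \cite{PH} treated linear perturbations of the toroidal vacuum field. The closest work to ours is \cite{DZW}. It shows that, for a Zariski-open set of axisymmetric data, a twice differentiable family of quasi-axisymmetric equilibria cannot displace the circular axis non-axisymmetrically at first order, except by a rigid motion. \cite{PS} prove axisymmetry for analytic equilibria whose field strength is constant on flux surfaces. These results do not address a general stellarator with a strongly non-circular axis, such as a quasi-helical one.

Here we prove the conjecture for generic profiles, with no restriction on the shape of the axis, the helicity or the distance from axisymmetry (Theorem~\ref{thm:main}). It is enough that finitely many Taylor coefficients of a single profile lie off a fixed algebraic hypersurface. Behind this is a dichotomy. Axisymmetric equilibria depend on free functions, whereas the Taylor coefficients of all other quasi-symmetric equilibria, to any order, lie in algebraic varieties of bounded dimension (Theorem~\ref{thm:finite}). We also find that, away from axisymmetry, a small piece of one flux surface determines the whole equilibrium, including its pressure gradient and current (Theorem~\ref{thm:surface}).

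We do not prove the full conjecture: the finite-dimensional family is not shown to be empty. Nor do we compute the hypersurface.

Instead of carrying out the prolongation, we bound the size of its outcome. For this we linearise the equations at a generic point using K\"ahler differentials, as in \cite{Jo}, and apply the theorem of \cite{Ga} on characteristic varieties. The use of that theorem for nonlinear equations follows \cite{Ma}.

\section{Quasi-symmetric equilibria}

We work in Euclidean $\R^3$, with metric $g$ and volume-form $\Omega$. For a nowhere-zero field $B$ we write $J=\curl B$, $b=B/|B|$ and $\kappa=(b\cdot\nabla)b$. Smooth means $C^\infty$.

\begin{defn}
A {\em quasi-symmetric equilibrium} on a connected open set $Q\subset\R^3$ consists of smooth vector fields $B$ and $u$, with $B$ nowhere zero, and a smooth function $\psi$, such that
\begin{gather}
\div B=0,\qquad L_u\Omega=0,\qquad [u,B]=0,\qquad L_uB^\flat=0, \label{eq:qs}\\
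B\times u=\nabla\psi,\qquad u\cdot B=C(\psi),\qquad J\times B=\nabla p(\psi), \label{eq:mhs}
\end{gather}
for some smooth functions $C$ and $p$.
\end{defn}

Equations (\ref{eq:qs}) say that $u$ is a quasi-symmetry \cite[\S4]{BKM}. For MHS fields, constancy of $u\cdot B$ on flux surfaces is then automatic, and the definition agrees with the usual one in Boozer coordinates when irrational surfaces are dense \cite[\S9]{BKM}. Vacuum and force-free fields are allowed.

We use the notation
\begin{equation}
E=|B|^2,\quad P=p+\tfrac12E,\quad \dot P=B\cdot\nabla P,\quad Y=B\times\nabla P,\quad W=|\nabla\psi|^2=E|u|^2-C^2 .
\end{equation}
Force balance reads $(B\cdot\nabla)B=\nabla P$, so $Y$ points along the binormal of the fieldlines and $|Y|=|B|^3|\kappa|$.

Call a tensor {\em invariant} if $L_u$ annihilates it. By (\ref{eq:qs})-(\ref{eq:mhs}), $\psi,E,P,b$ and $b^\flat$ are invariant. If two 1-forms $v^\flat,v'^\flat$ are invariant then so is the vector field $v\times v'$, since $i_{v\times v'}\Omega=v^\flat\wedge v'^\flat$. In particular $Y$ is invariant. The tensor $S=L_ug$ is trace-free and $S(B,\cdot)=0$. Expanding $(B\times\nabla P)\cdot(B\times u)$ gives
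\begin{equation}
Y\cdot\nabla\psi=-C\dot P. \label{eq:Ypsi}
\end{equation}

\begin{defn}
A {\em magnetic axis} is a closed embedded curve $\Gamma\subset Q$ on which $\psi$ and $d\psi$ vanish and the Hessian of $\psi$ is positive definite on the normal planes.
\end{defn}

This is the usual non-degenerate elliptic axis, the sign of $\psi$ being fixed by that of $u$. It is surrounded by nested flux surfaces. Lemma~\ref{lem:axis} shows that $\Gamma$ is a $u$-line, and we scale $u$ to give it period $2\pi$. Let $2\pi\Psi$ and $2\pi I$ be the toroidal magnetic flux and toroidal current inside a flux surface, and let $\iota$ be its rotational transform. By a {\em profile} we mean any one of $p,C,I,\iota$, regarded as a function of either $\psi$ or $\Psi$.

Our main result is the following.

\begin{thm}
\label{thm:main}
There are an integer $k$ and a non-zero polynomial $\cP\in\Z[z_1,\dots,z_k]$ with the following property. If a quasi-symmetric equilibrium with a magnetic axis $\Gamma$ has a profile $f$ such that
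\begin{equation}
\cP\big(f'(0),\dots,f^{(k)}(0)\big)\ne0, \label{eq:generic}
\end{equation}
then near $\Gamma$ the field $u$ generates rotation about a straight line and $B$ is axisymmetric. If in addition $B$ is real-analytic, it is axisymmetric throughout $Q$.
\end{thm}

The polynomial does not depend on the equilibrium. Condition (\ref{eq:generic}) holds on an open dense set of full measure in the space of $k$-jets of $f$, and nothing is asked of the other profiles. For vacuum fields the relevant profile is $\iota$.

Theorem~\ref{thm:main} will follow from a local statement. Let $\sigma$ be the trace-free part of the restriction of $\nabla b+\nabla b^T$ to the plane $b^\perp$.

\begin{defn}
\label{def:nondeg}
A point of $Q$ is {\em non-degenerate} if there
\begin{enumerate}
\item[(i)] $C\dot P\neq0$,
\item[(ii)] $B$, $Y$ and $[B,Y]$ are linearly independent,
\item[(iii)] $\sigma\ne0$,
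\item[(iv)] $u\cdot\nabla W\ne0$.
\end{enumerate}
\end{defn}

Condition (iv) fails if $u$ is a Killing field. By {\em jet variables} we mean the components of $B$ and $u$, their Cartesian derivatives of all orders, and the derivatives $p^{(j)}(\psi)$, $C^{(j)}(\psi)$ for $j\ge1$.

\begin{thm}
\label{thm:finite}
There is an integer $D$ with the following property. For each finite list $F=(F_1,\dots,F_m)$ of jet variables there is an algebraic set $\mathcal Z_F\subset\mathbb C^m$, defined over $\Q$ and of dimension at most $D$, which contains $F(x)$ whenever $x$ is a non-degenerate point of a quasi-symmetric equilibrium or a limit of such points.

Furthermore, $B$ and $u$ are real-analytic on an open dense subset of the set of non-degenerate points.
\end{thm}

The force of the theorem is that $D$ does not grow with $m$. For comparison, in the axisymmetric Grad-Shafranov equation the functions $p$ and $C$ are free.

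\section{Near the magnetic axis}

In this section we show that near an axis, the only way to avoid non-degenerate points is axisymmetry. Write $\Theta=\div b=-\dot P/|B|^3$.

\begin{lem}
\label{lem:axis}
At every point of a magnetic axis $\Gamma$, the quantities $C$, $\kappa$, $Y\cdot\nabla\dot P$ and $Y\cdot\nabla\Theta$ are non-zero and $B,Y,[B,Y]$ are independent. Moreover $\Gamma$ is a $u$-line, and all nearby $u$-lines close after one toroidal turn with the same period.
\end{lem}

\begin{proof}
$B$ and $u$ preserve $\psi$, so they are tangent to $\Gamma$. Differentiating (\ref{eq:Ypsi}) along $Y$, we obtain
\begin{equation}
C(0)\,Y\cdot\nabla\dot P=-\operatorname{Hess}\psi\,(Y,Y)\quad\text{on }\Gamma. \label{eq:hess}
\end{equation}
A closed curve has non-zero curvature somewhere, and there $Y$ is a non-zero normal vector. So $C(0)\neq0$. Hence $u\ne0$ on $\Gamma$, which is therefore a $u$-line. As $Y$ is invariant, it is non-zero all along $\Gamma$, and so are $\kappa$ and $Y\cdot\nabla\dot P$.

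By (\ref{eq:Ypsi}), $\dot P=0$ on $\Gamma$, so $Y\cdot\nabla\Theta=-Y\cdot\nabla\dot P/|B|^3\neq0$ there. On $\Gamma$ the independent vectors $B,Y$ lie in the kernel of $dP$. The vector $[B,Y]$ does not, because $Y\cdot\nabla P\equiv0$ gives $[B,Y]\cdot\nabla P=-Y\cdot\nabla\dot P$.

The return map of $u$ to a small transverse disc preserves orientation, $P$ and $\psi$. The level curves of $P$ in the disc are regular, and $\psi$ is strictly convex along them. So the return map is the identity. Let $T(x)$ be the period of the $u$-line through $x$ and $\Phi$ the flow of $u$. Pulling back $B^\flat$ by the identity map $x\mapsto\Phi_{T(x)}(x)$ gives $C\,dT=0$, so $T$ is constant (cf.~\cite[\S8]{BKM}).
\end{proof}

\begin{lem}
\label{lem:sigma}
If $\sigma=0$ and $b\times\nabla\Theta\ne0$ on an open set, then $S=0$ there.
\end{lem}

\begin{proof}
Let $\omega=b\cdot\curl b$. The hypothesis $\sigma=0$ says
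\begin{equation}
\partial_ib_j=b_i\kappa_j+\tfrac12\Theta(\delta_{ij}-b_ib_j)+\tfrac12\omega\,\epsilon_{ijl}b_l .
\end{equation}
Insert this in $\partial_j\partial_ib_j=\partial_i\Theta$ and take the part perpendicular to $b$. With $v=\nabla\Theta-(b\cdot\nabla\Theta)b$, the result is
\begin{equation}
v=\tfrac12v+\omega\,b\times\kappa-\tfrac12b\times\nabla\omega,\qquad\text{that is,}\qquad v=b\times(2\omega\kappa-\nabla\omega).
\end{equation}
Now $\Theta$, $\omega$ and $\kappa^\flat=L_bb^\flat$ are invariant. So the 1-form $v^\flat$ is invariant by its definition, and the vector field $v$ is invariant by the last formula. Hence $S(v,\cdot)=0$. A trace-free symmetric tensor which annihilates the independent vectors $b$ and $v$ is zero.
\end{proof}

\begin{lem}
\label{lem:thin}
If $u\cdot\nabla W=0$ near a magnetic axis, then $S=0$ near it.
\end{lem}

\begin{proof}
Off $\Gamma$, let $\alpha=W^{-1/2}$, $n=\alpha\nabla\psi$ and $e=b\times n$. We have $S(\nabla\psi,\nabla\psi)=-u\cdot\nabla W=0$. Since $S$ is trace-free and annihilates $b$,
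\begin{equation}
S=s\,(n^\flat\otimes e^\flat+e^\flat\otimes n^\flat)
\end{equation}
for a function $s$. In particular, $u$ preserves the induced metric $g_\Sigma$ of each flux surface $\Sigma$.

Let $h=\frac12L_ng|_\Sigma$ be the second fundamental form. The 1-form $n^\flat=\alpha\,d\psi$ is invariant, so $[u,n]=-se$. Also $L_nn^\flat|_\Sigma=-d\log\alpha$. Therefore, with $t=\alpha s$,
\begin{equation}
L_uh=\tfrac12\big(L_nS+L_{[u,n]}g\big)\big|_\Sigma=-\frac1{2\alpha}L_{te}\,g_\Sigma .
\end{equation}
The Gauss curvature $\det h$ is intrinsic, hence invariant. So the cofactor tensor $h^*$ of $h$ contracts to zero with $L_{te}g_\Sigma$. By the Codazzi equations $h^*$ is divergence-free, and we obtain
\begin{equation}
\div_\Sigma(tZ)=0,\qquad\text{where } Z=h^*e=h_{bb}\,e-h_{be}\,b .
\end{equation}
Write $\kappa_n=\kappa\cdot n$ and $\kappa_e=\kappa\cdot e$. Integrating $\div_\Sigma(t^2\kappa_eZ)$ over the torus $\Sigma$ yields
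\begin{equation}
\int_\Sigma t^2\,\big(Z\cdot\nabla\kappa_e-\kappa_e\div_\Sigma Z\big)\,dA=0. \label{eq:integral}
\end{equation}

Now let $\Sigma$ shrink to $\Gamma$. The entries $h_{bb}=-\kappa_n$ and $h_{be}=-n\cdot(e\cdot\nabla)b$ stay bounded. So do $(b\cdot\nabla)n=h_{bb}b+h_{be}e$ and $(b\cdot\nabla)e=-h_{be}n-\kappa_eb$, and therefore also $b\cdot\nabla h_{be}$, $b\cdot\nabla\kappa_e$, $\div_\Sigma b$ and $\div_\Sigma e$. On the other hand, $h_{ee}=\alpha\operatorname{Hess}\psi\,(e,e)$ tends uniformly to $+\infty$, and
\begin{equation}
(e\cdot\nabla)n=h_{ee}\,e+O(1),\qquad (e\cdot\nabla)e=-h_{ee}\,n+O(1).
\end{equation}
Hence $Z\cdot\nabla\kappa_e=h_{ee}\kappa_n^2+O(1)$ and $\div_\Sigma Z=-h_{ee}\kappa_e+O(1)$. The bracket in (\ref{eq:integral}) is thus $h_{ee}|\kappa|^2+O(1)$. By Lemma~\ref{lem:axis} it is positive on all sufficiently thin tori, so $t=0$ on them.
\end{proof}

\begin{thm}
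\label{thm:dichotomy}
For a quasi-symmetric equilibrium with a magnetic axis $\Gamma$, either some point of $\Gamma$ is a limit of non-degenerate points, or $u$ generates rotation about a straight line in a neighbourhood of $\Gamma$.
\end{thm}

\begin{proof}
Suppose a tube about $\Gamma$ contains no non-degenerate point. By Lemma~\ref{lem:axis} we can shrink it so that $C$, $d\dot P$ and $b\times\nabla\Theta$ do not vanish in it and condition (ii) holds throughout. Let $O$ be the open subset where $u\cdot\nabla W\neq0$. Since $\dot P\ne0$ on a dense set, $\sigma=0$ on $O$. By Lemma~\ref{lem:sigma}, $S=0$ on $O$, which implies $u\cdot\nabla W=0$ there. So $O$ is empty.

By Lemma~\ref{lem:thin}, $u$ is a Killing field near $\Gamma$. A Euclidean Killing field with a non-trivial closed orbit generates a rotation.
\end{proof}

\section{One flux surface determines the equilibrium}

Where $d\psi\ne0$, the fields $B$ and $u$ are independent, commute and preserve $\psi$. So there are local coordinates $(\psi,\tau,\theta)$ with $B=\partial_\tau$ and $u=\partial_\theta$. Let $X(\psi,\tau,\theta)\in\R^3$ be the position, denote derivatives by subscripts, and put
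\begin{equation}
E=X_\tau\cdot X_\tau,\qquad C=X_\tau\cdot X_\theta,\qquad K=X_\tau\cdot X_\psi .
\end{equation}
Then $B^\flat=E\,d\tau+C\,d\theta+K\,d\psi$, and (\ref{eq:qs})-(\ref{eq:mhs}) become a polynomial system for $X$ and $p$:
\begin{equation}
X_\psi\cdot(X_\tau\times X_\theta)=1,\qquad E_\theta=K_\theta=C_\theta=C_\tau=p_\theta=p_\tau=0,\qquad K_\tau=E_\psi+p_\psi. \label{eq:system}
\end{equation}
The Cartesian gradient is $\nabla=(\nabla\psi)\partial_\psi+(\nabla\tau)\partial_\tau+(\nabla\theta)\partial_\theta$, with
\begin{equation}
\nabla\psi=X_\tau\times X_\theta,\qquad\nabla\tau=X_\theta\times X_\psi,\qquad\nabla\theta=X_\psi\times X_\tau. \label{eq:grad}
\end{equation}
So every jet variable is a polynomial in the derivatives of $X$ and $p$. From (\ref{eq:system}) one recovers
\begin{equation}
\div B=0,\qquad X_{\tau\tau}=\nabla P,\qquad \curl B=-p'u-C'B, \label{eq:conseq}
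\end{equation}
the last because $dB^\flat=-p'\,d\psi\wedge d\tau+C'\,d\psi\wedge d\theta$. These are algebraic consequences of (\ref{eq:system}) and its derivatives, as are all the identities in this section.

Call $\partial_\tau^i\partial_\theta^jX$, for $i,j\ge0$, the {\em tangential derivatives}. They depend only on one flux surface and on $B,u$ along it. Note that $E$, $C$, $\dot P=\frac12E_\tau$ and $W$ are polynomials in them.

\begin{thm}
\label{thm:surface}
Where $EC\dot PW_\theta\ne0$, every jet variable is given by a universal polynomial, with rational coefficients, in the tangential derivatives and $1/(EC\dot PW_\theta)$.

In particular, suppose two real-analytic quasi-symmetric equilibria on $Q$ share a piece of flux surface, with the same $B$ and $u$ on it and $C\dot P\,u\cdot\nabla W\ne0$ at one of its points. Then they have the same $B$, $u$ and $\nabla p$ throughout $Q$.
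\end{thm}

\begin{proof}
Let $\mathcal A$ be the algebra of such polynomials. It is stable under $\partial_\tau$ and $\partial_\theta$. Define
\begin{equation}
V=-\frac{Y}{C\dot P}=-\frac{X_\tau\times X_{\tau\tau}}{C\dot P},
\end{equation}
whose components lie in $\mathcal A$. By (\ref{eq:Ypsi}), $V\cdot\nabla\psi=1$, so $V\cdot\nabla=\partial_\psi-a\,\partial_\tau-c\,\partial_\theta$ for some $a,c$. The conditions $V\cdot\nabla P=0$ and $V\cdot B=0$ give $P_\psi=aP_\tau$ and $K=aE+cC$. Thus $a_\theta=c_\theta=0$, and
\begin{equation}
[V\cdot\nabla,\partial_\tau]=a_\tau\partial_\tau+c_\tau\partial_\theta,\qquad[V\cdot\nabla,\partial_\theta]=0. \label{eq:comm}
\end{equation}
Since $E_\psi=2P_\psi-2p'=aE_\tau-2p'$, the last equation of (\ref{eq:system}) becomes
\begin{equation}
Ea_\tau+Cc_\tau=-p'. \label{eq:ac}
\end{equation}
Apply $V\cdot\nabla$ to $X_\tau\cdot X_\theta=C$, using (\ref{eq:comm}). With $G=V_\tau\cdot u+V_\theta\cdot B\in\mathcal A$, this gives $C'=G+Ca_\tau+|u|^2c_\tau$. Eliminating $a_\tau$ by (\ref{eq:ac}),
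\begin{equation}
EC'+Cp'=EG+Wc_\tau. \label{eq:key}
\end{equation}
In this equation only $G$ and $W$ depend on $\theta$. Differentiating in $\theta$ gives $c_\tau=-EG_\theta/W_\theta\in\mathcal A$. So the right side $H$ of (\ref{eq:key}) is in $\mathcal A$. Differentiating in $\tau$ gives
\begin{equation}
C'=\frac{H_\tau}{2\dot P},\qquad\text{and then}\qquad p'=\frac{H-EC'}{C}.
\end{equation}
Hence $C'$, $p'$ and, by (\ref{eq:ac}), $a_\tau$ are in $\mathcal A$.

As $(V\cdot\nabla)X=V$, induction with (\ref{eq:comm}) shows that $V\cdot\nabla$ preserves $\mathcal A$. The frame $(V,B,u)$ has components in $\mathcal A$ and determinant $1$, so the Cartesian derivatives preserve $\mathcal A$ too. Finally $p^{(j+1)}=(V\cdot\nabla)^jp'$, and likewise for $C$. This proves the first statement. The second follows because the two equilibria have the same Taylor series at a point.
\end{proof}

Equation (\ref{eq:key}) plays the role of the quasi-symmetric Grad-Shafranov equation of \cite{BKM}. It is a version of the relation between parallel current, local magnetic shear and torsion used in \cite{He}. Motion of fieldlines along their binormals was exploited for isodynamic fields in \cite{Sc}, and a surface-by-surface approach to quasi-symmetry appears in \cite{Se}. The new point is that dependence of $W$ on $\theta$ allows us to solve for $p'$ and $C'$.

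\section{Linearisation at a generic point}

It remains to show that only boundedly many tangential derivatives can be algebraically independent.

Let $\cR$ be the polynomial ring over $\Q$ in the components of $X$, in $p$ and in all their formal derivatives. It has commuting derivations $\partial_\psi,\partial_\tau,\partial_\theta$. Let $\mathfrak I$ be the ideal generated by the equations (\ref{eq:system}) and their derivatives. We use (\ref{eq:grad}) as the definition of $\nabla\psi,\nabla\tau,\nabla\theta$, and extend the dot product bilinearly, so that $|\xi|^2$ means $\xi\cdot\xi$ even for complex $\xi$.

Two more elements of $\cR$ are needed. With $\Pi=E\,\mathrm{Id}-BB^T$ and $A=\Pi(\nabla B+\nabla B^T)\Pi$, put
\begin{equation}
\Xi=2\tr(A^2)-(\tr A)^2 .
\end{equation}
If $e_1,e_2$ is an orthonormal basis of $B^\perp$ and $m_\pm=e_1\pm ie_2$, then
\begin{equation}
\Xi=A(m_+,m_+)\,A(m_-,m_-). \label{eq:Xi}
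\end{equation}
Secondly, let
\begin{equation}
q(z)=|z\nabla\psi+\nabla\tau|^2=Wz^2+2(\nabla\psi\cdot\nabla\tau)z+|\nabla\tau|^2,
\end{equation}
and let $\rho$ be the resultant of $q$ and $q_\theta$, regarded as quadratics in $z$. Define
\begin{equation}
\cN=E\,W\,C\,\dot P\,|Y|^2\,\det\big(B,Y,[B,Y]\big)\;\Xi\;W_\theta\;\rho\ \in\cR .
\end{equation}

\begin{lem}
\label{lem:N}
At a non-degenerate point of a quasi-symmetric equilibrium, $d\psi\neq0$, and $\cN\neq0$ for any choice of the coordinates $(\psi,\tau,\theta)$.
\end{lem}

\begin{proof}
By (\ref{eq:Ypsi}) and (i), $Y$ and $\nabla\psi$ are non-zero. By (\ref{eq:Xi}) and (iii), $\Xi\ne0$. Only $\rho$ is left to check. The real quadratic $q$ has non-real roots, so $\rho=0$ would imply $q_\theta=rq$ at the point, for some real $r$. The discriminant of $q$ is $-4|\nabla\psi\times\nabla\tau|^2=-4|u|^2$. Thus $W_\theta=rW$ and $(|u|^2)_\theta=2r|u|^2$. From $W=E|u|^2-C^2$ we deduce $r(W+2C^2)=0$. So $W_\theta=0$, contrary to (iv).
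\end{proof}

Now fix a prime ideal $\mathfrak p\subset\cR$ which is stable under the derivations, contains $\mathfrak I$ and does not contain $\cN$. Let $\cK$ be the field of fractions of $\cR/\mathfrak p$. Let $\cT\subset\cK$ be the subfield generated by the tangential derivatives. By Theorem~\ref{thm:surface} it contains all the jet variables.

\begin{thm}
\label{thm:trdeg}
$\cT$ has finite transcendence degree over $\Q$.
\end{thm}

The proof occupies the next two sections. Let $\delta:\cK\to\cM$ be the universal derivation to the $\cK$-vector space $\cM$ of K\"ahler differentials over $\Q$. One can think of $\delta$ as an arbitrary first variation of the solution. In characteristic zero, elements of $\cK$ are algebraically independent iff their differentials are linearly independent. The rule $\partial(f\,\delta f_1)=(\partial f)\,\delta f_1+f\,\delta(\partial f_1)$ makes $\cM$ a module over the ring of differential operators
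\begin{equation}
\mathcal D=\cK[\partial_\psi,\partial_\tau,\partial_\theta]=\cK[\nabla_1,\nabla_2,\nabla_3].
\end{equation}
It is generated by $\delta p$ and the components of $w=\delta X$. Theorem~\ref{thm:trdeg} says that the components of the $\partial_\tau^i\partial_\theta^jw$ span a finite-dimensional space.

Let $\cK_0\subset\cK$ be the subfield generated by $E,C,K,p$ and their derivatives, and let $\cM_0$ be the $\cK$-span of $\delta\cK_0$. It is a $\mathcal D$-submodule. Quasi-symmetry enters through
\begin{equation}
\partial_\theta\,\delta f=0\qquad\text{for all }f\in\cK_0. \label{eq:thetaconst}
\end{equation}

\section{Deformations that keep the field strength}

The quotient $\cM/\cM_0$ describes variations which leave $B^\flat$ and $p$ unchanged in the coordinates $(\psi,\tau,\theta)$. We will use the following theorem of \cite{Ga}.

\begin{thm}[Gabber]
Let $\mathcal D$ be a filtered ring whose associated graded ring is a commutative Noetherian $\Q$-algebra, and let $M$ be a finitely generated $\mathcal D$-module with a good filtration. Then the radical of the annihilator of $\gr M$ is closed under the Poisson bracket induced by the commutator.
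\end{thm}

\begin{prop}
\label{prop:flex}
$\cM/\cM_0$ is finite-dimensional over $\cK$.
\end{prop}

\begin{proof}
The module $M=\cM/\cM_0$ is generated by the components of $w$. For $i=\psi,\tau,\theta$, the quantities $X_\tau\cdot X_i$ and $X_{\tau\tau}\cdot X_i=P_i$ lie in $\cK_0$. Applying $\delta$ to them and to the Jacobian in (\ref{eq:system}), we obtain in $M$, in Cartesian components,
\begin{align}
\nabla_jw_j&=0, \label{eq:F1}\\
(B\cdot\nabla)w_j+B_l\nabla_jw_l&=0, \label{eq:F2}\\
(B\cdot\nabla)^2w_j+(\nabla_lP)\nabla_jw_l&=0. \label{eq:F3}
\end{align}
Take the divergence of (\ref{eq:F3}) and subtract $(B\cdot\nabla)^2$ applied to (\ref{eq:F1}). The third-order terms cancel, leaving a second-order relation with principal symbol
\begin{equation}
2(B\cdot\xi)(\nabla_jB_l)\,\xi_l\hat w_j+|\xi|^2\,\nabla P\cdot\hat w. \label{eq:F4}
\end{equation}

Filter $\mathcal D$ by order, so that $\gr\mathcal D=\cK[\xi]$, and give $M$ the filtration generated by $w$. Let $\xi\ne0$ be a point of the support of $\gr M$ over the algebraic closure $\bar\cK$. Then there is $\hat w\ne0$ in $\bar\cK^3$ for which (\ref{eq:F4}) vanishes and
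\begin{equation}
\xi\cdot\hat w=0,\qquad(B\cdot\xi)\hat w+(B\cdot\hat w)\xi=0 .
\end{equation}
Contracting the second equation with $B$ shows that one of $B\cdot\xi$, $B\cdot\hat w$ is zero, and then the equation shows that both are. Since $E\neq0$, it follows that $\hat w$ is a multiple of $B\times\xi$. So (\ref{eq:F4}) gives $|\xi|^2\,Y\cdot\xi=0$.

By the Nullstellensatz, the radical of the annihilator of $\gr M$ contains $B\cdot\xi$ and $|\xi|^2\,Y\cdot\xi$. By Gabber's theorem it also contains their Poisson bracket
\begin{equation}
|\xi|^2\,[B,Y]\cdot\xi-2\,(\xi_j\xi_l\nabla_jB_l)\,Y\cdot\xi .
\end{equation}
Suppose $\xi\neq0$ is a common zero of these three polynomials. If $Y\cdot\xi=0$, then $\xi$ is a multiple of $B\times Y$, and $|B\times Y|^2=E|Y|^2\neq0$. Hence $[B,Y]\cdot\xi=0$, which contradicts $\det(B,Y,[B,Y])\ne0$. If $Y\cdot\xi\neq0$, then $|\xi|^2=0$ and $\xi_j\xi_l\nabla_jB_l=0$. But a null vector in $B^\perp$ is a multiple of $m_+$ or $m_-$, so this contradicts $\Xi\neq0$, by (\ref{eq:Xi}).

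Thus $\gr M$ is supported at $\xi=0$, and so it is finite-dimensional.
\end{proof}

\section{Variation along the fieldlines}

We now let the field strength and the profiles vary too. The idea is that a variation of $B$ which is rapid along the fieldlines must have a complex null wavevector, by the equations for $\div B$ and $\curl B$. Quasi-symmetry requires the wavevector to be orthogonal to $u$ and constant along the $u$-lines. The two requirements are incompatible when $\rho\ne0$.

\begin{prop}
\label{prop:tau}
Each component of each $\partial_\theta^jw$ is annihilated by a non-zero element of $\cK[\partial_\tau]$.
\end{prop}

\begin{proof}
Let $\mathcal E=\cK((\partial_\tau^{-1}))$ be the skew field of formal pseudo-differential operators and $\cO=\cK[[\partial_\tau^{-1}]]$ its subring of operators of order at most zero. The ring $\cO$ is local and Noetherian, with maximal ideal $\partial_\tau^{-1}\cO=\cO\partial_\tau^{-1}$. Let $\hat\cM=\mathcal E\otimes_{\cK[\partial_\tau]}\cM$. As $\mathcal E$ contains the skew field of fractions of $\cK[\partial_\tau]$, the kernel of $\cM\to\hat\cM$ consists of the elements annihilated by a non-zero element of $\cK[\partial_\tau]$. The operators $\partial_\psi,\partial_\theta$ extend to $\hat\cM$ by the Leibniz rule, acting on the coefficients of elements of $\mathcal E$. They commute with each other and with $\partial_\tau^{\pm1}$. So it suffices to show that $w=0$ in $\hat\cM$.

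The Eulerian variation $f\mapsto\delta f-w\cdot\nabla f$ is a derivation which commutes with $\nabla$. Applied to $B$ and $u$ it gives
\begin{equation}
\beta=\partial_\tau w-(w\cdot\nabla)B,\qquad\upsilon=\partial_\theta w-(w\cdot\nabla)u .
\end{equation}
Let $\Lambda\subset\hat\cM$ be the $\cO$-module generated by the components of $\partial_\theta^j\beta$, $j\ge0$. It is stable under $\partial_\theta$. Inverting the first formula by a Neumann series shows that the components of $w$ lie in $\partial_\tau^{-1}\Lambda$. Hence those of $w$ and $\upsilon$ lie in $\Lambda$, and it is enough to prove $\Lambda=0$.

First, $\Lambda$ is finitely generated. Indeed, Proposition~\ref{prop:flex} implies $\mathcal E\otimes(\cM/\cM_0)=0$, so $\hat\cM$ is spanned over $\mathcal E$ by $\delta\cK_0$. The components of $\beta$ therefore lie in $\sum_{i=1}^r\cO\,\partial_\tau^l\,\delta f_i$ for some $l$ and some $f_1,\dots,f_r\in\cK_0$. By (\ref{eq:thetaconst}) this module is stable under $\partial_\theta$. So it contains $\Lambda$, and $\cO$ is Noetherian.

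Next take the Eulerian variation of (\ref{eq:conseq}). The elements $\delta p'$ and $\delta C'$ are annihilated by $\partial_\tau$, so they vanish in $\hat\cM$. Thus
\begin{equation}
\div\beta=0,\qquad\curl\beta=-p'\upsilon-C'\beta+(w\cdot\nabla p')u+(w\cdot\nabla C')B .
\end{equation}
The right side and $\beta_\theta$ have components in $\Lambda$. Hence, modulo $\Lambda$,
\begin{equation}
\nabla\psi\cdot\beta_\psi+\nabla\tau\cdot\beta_\tau\equiv0,\qquad\nabla\psi\times\beta_\psi+\nabla\tau\times\beta_\tau\equiv0. \label{eq:divcurl}
\end{equation}
Since $W\ne0$, these can be solved for $\beta_\psi$, whose components therefore lie in $\partial_\tau\Lambda$. In other words, the operator $\eta=\partial_\tau^{-1}\partial_\psi$ maps the components of $\beta$ into $\Lambda$. It commutes with $\partial_\theta$, and for $R\in\cO$ and $y\in\hat\cM$,
\begin{equation}
\eta(Ry)=\partial_\tau^{-1}R_\psi\,y+(\partial_\tau^{-1}R\,\partial_\tau)\,\eta y .
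\end{equation}
So $\eta$ preserves $\Lambda$ and induces a $\cK$-linear map on the finite-dimensional $\cK$-vector space $\bar\Lambda=\Lambda/\partial_\tau^{-1}\Lambda$. Applying $\partial_\tau^{-1}$ to (\ref{eq:divcurl}), we find for the image $\bar\beta$ of $\beta$ that
\begin{equation}
(\eta\nabla\psi+\nabla\tau)\cdot\bar\beta=0,\qquad(\eta\nabla\psi+\nabla\tau)\times\bar\beta=0 .
\end{equation}
The formula for a vector triple product then gives $q(\eta)\bar\beta=0$.

Let $\mu\in\cK[z]$ be the monic minimal polynomial of $\eta$ on $\bar\Lambda$. The operator $\partial_\theta$ acts on $\bar\Lambda$ and commutes with $\eta$, so $0=[\partial_\theta,\mu(\eta)]=\mu_\theta(\eta)$. As $\mu_\theta$ has lower degree than $\mu$, it is zero. Consequently every root of $\mu$ in $\bar\cK$ is annihilated by $\partial_\theta$. If such a root were a root of $q$, it would also be a root of $q_\theta$, contradicting $\rho\neq0$. So $q(\eta)$ is invertible on $\bar\Lambda$, and $\bar\beta=0$. The components of the $\partial_\theta^j\bar\beta$ span $\bar\Lambda$, so $\bar\Lambda=0$. By Nakayama's lemma, $\Lambda=0$.
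\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trdeg}]
By Proposition~\ref{prop:flex}, each component of $w$ is mapped into $\cM_0$ by a non-zero element of $\cK[\partial_\theta]$. By (\ref{eq:thetaconst}), each element of $\cM_0$ lies in a finite-dimensional subspace stable under $\partial_\theta$. So the span of the components of all the $\partial_\theta^jw$ is spanned by finitely many of them. By Proposition~\ref{prop:tau}, each of these generates a finite-dimensional $\cK[\partial_\tau]$-module. The sum of those modules contains the components of all the $\partial_\tau^i\partial_\theta^jw$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By the Ritt-Raudenbush theorem \cite[Ch.~III]{Ko}, the radical of $\mathfrak I$ is a finite intersection of prime ideals which are stable under the derivations. Let $\mathfrak p_1,\dots,\mathfrak p_r$ be those which do not contain $\cN$. Let $D$ be an upper bound for the transcendence degrees of the corresponding fields $\cT$, which are finite by Theorem~\ref{thm:trdeg}.

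Given a list $F$ of jet variables, regard them as elements of $\cR$. Let $\mathcal Z_i$ be the zero set of all polynomials $\varphi$ over $\Q$ such that $\varphi(F)\in\mathfrak p_i$. The $F_j$ lie in $\cT$ by Theorem~\ref{thm:surface}, so $\dim\mathcal Z_i\le D$. Put $\mathcal Z_F=\bigcup_i\mathcal Z_i$.

Evaluation at a non-degenerate point $x$ of an equilibrium is a homomorphism $\cR\to\R$. Its kernel is a prime ideal containing $\mathfrak I$, so it contains one of the primes in the decomposition. By Lemma~\ref{lem:N} it does not contain $\cN$. Hence it contains some $\mathfrak p_i$, and $F(x)\in\mathcal Z_F$. Limits of such points are covered by continuity.

For analyticity, take a coordinate patch consisting of non-degenerate points. The ring $\cR$ is countable, and the boundary of the zero set of each of its elements is nowhere dense. By Baire's theorem there is a dense set of points $x$ on none of these boundaries. For such $x$, every element of $\cR$ which vanishes at $x$ vanishes near $x$. So the kernel $\mathfrak p$ of evaluation at $x$ is stable under the derivations, and Theorem~\ref{thm:trdeg} applies to it.

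Choose $j$ so that $\cT$ is algebraic over the field generated by the tangential derivatives of order at most $j$. Differentiating the minimal polynomials of those of order $j+1$ shows that the list $y$ of tangential derivatives of order at most $j+1$ generates $\cT$. By the proof of Theorem~\ref{thm:surface}, $\nabla$ preserves $\cT$. So near $x$ we have a closed system $\nabla y=R(y)$, with $R$ rational and regular at $y(x)$. Integrating it along rays from $x$ shows that $y$, which includes $B$ and $u$, is real-analytic near $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $u$ does not generate a rotation near $\Gamma$. By Theorem~\ref{thm:dichotomy}, some $x\in\Gamma$ is a limit of non-degenerate points. After a rigid motion, $x$ is the origin, $B(x)$ points along the third axis, and on the plane $x_3=0$,
\begin{equation}
\psi=\tfrac12(\lambda_1^2x_1^2+\lambda_2^2x_2^2)+O(|x|^3),\qquad\lambda_1,\lambda_2>0 .
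\end{equation}
We have
\begin{equation}
\Psi(t)=\frac1{2\pi}\int_{\psi\le t}B_3\,dx_1dx_2,\qquad I(t)=\frac1{2\pi}\int_{\psi\le t}J_3\,dx_1dx_2,
\end{equation}
the integrals being over small discs in that plane. By the Morse lemma they are smooth functions of $t\geq0$. To compute their Taylor coefficients, reduce $\psi$ order by order to $\frac12(x_1^2+x_2^2)$, and use the fact that the moments of the unit disc are rational multiples of $\pi$. Since $\nabla\psi=B\times u$, the coefficients are universal polynomials over $\Q$ in $1/\lambda_1$, $1/\lambda_2$ and the jet variables at $x$. In particular $\Psi'(0)=B_3(x)/(\lambda_1\lambda_2)\neq0$.

By Lemma~\ref{lem:axis}, the $u$-lines near $\Gamma$ have period $2\pi$ and make one toroidal turn and some number $N$ of poloidal turns. The magnetic flux through a ribbon of $u$-lines joining $\Gamma$ to a flux surface is $\pm2\pi\psi$. It is also the poloidal flux minus $N$ times the toroidal flux, up to sign. As $\iota$ is the derivative of the poloidal flux with respect to the toroidal flux,
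\begin{equation}
\iota=N\pm\frac{d\psi}{d\Psi}.
\end{equation}

Now set $k=D+1$. For each profile $f$, we have shown that $f'(0),\dots,f^{(k)}(0)$ are universal rational functions over $\Q$ of $\lambda_1,\lambda_2$ and a finite list $F(x)$ of jet variables. Their denominators are monomials in $\lambda_1,\lambda_2,B_3(x)$, and $N$ does not appear. By Theorem~\ref{thm:finite}, $F(x)\in\mathcal Z_F$. Also $\lambda_1^2,\lambda_2^2$ are polynomials in $F(x)$, if we take $F$ to include the first derivatives of $B$ and $u$ and their values. So $(F(x),\lambda_1,\lambda_2)$ lies in a fixed algebraic set defined over $\Q$, of dimension at most $D$. Any $D+1$ regular functions on an open subset of such a set satisfy a non-trivial polynomial relation. Let $\cP$ be the product of these relations over the finitely many choices of profile and orientation, with denominators cleared. Then $\cP$ is independent of the equilibrium, and (\ref{eq:generic}) fails for every profile.

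Thus (\ref{eq:generic}) implies that near $\Gamma$, $u$ equals the generator $u_0$ of a rotation, and $[u_0,B]=0$ there. If $B$ is real-analytic, $[u_0,B]=0$ on all of the connected set $Q$.
\end{proof}

\begin{rem}\normalfont
Suppose $B$ and $u$ are real-analytic, there is a magnetic axis, and $B$ is not axisymmetric. Then non-degenerate points exist by Theorem~\ref{thm:dichotomy}. They are dense, because Definition~\ref{def:nondeg} asks for analytic functions not to vanish. So Theorem~\ref{thm:finite} applies at every point of $Q$. In particular, $p(\psi)$ and $C(\psi)$ satisfy algebraic ordinary differential equations which do not depend on the equilibrium, and so does $|B|^2$ along the fieldlines. The last fact may be compared with the approximate soliton structure of $|B|$ observed in \cite{Se}. It also follows that the conjecture holds for analytic equilibria whose pressure profile $p(\psi)$ satisfies no algebraic differential equation.
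\end{rem}

\section{Perspectives}

Is the exceptional family empty? By Theorem~\ref{thm:dichotomy} and Lemma~\ref{lem:N}, the full conjecture for analytic fields would follow if $\cN$ belonged to the radical of $\mathfrak I$. That is a local and purely algebraic question, but our method does not answer it. Propositions~\ref{prop:flex} and \ref{prop:tau} use only leading terms, whereas emptiness would depend on lower-order compatibility conditions of the kind computed near a circular axis in \cite{DZW}.

An explicit $D$ and $\cP$ would be valuable. Without them we cannot say whether a given simple profile, such as a pressure linear in the flux, satisfies (\ref{eq:generic}). For vacuum fields, we have shown that exact quasi-symmetry is confined to a finite-dimensional set of rotational transform profiles, but we have not excluded it.

For fields which are smooth but not analytic, we obtain axisymmetry only near the axis. Extending it outwards requires a unique continuation theorem across flux surfaces on which the conditions of Definition~\ref{def:nondeg} may fail.

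Finally, our results concern exact quasi-symmetry and put no bound on the accuracy that optimisation can reach. They do show that exact quasi-symmetry cannot give a stellarator the freedom of profiles that a tokamak has. It would be interesting to turn Theorem~\ref{thm:surface} into a lower bound for the symmetry breaking caused by a change of pressure.

\begin{thebibliography}{BKM}

\bibitem[Bo]{Bo} A.H.~Boozer, Transport and isomorphic equilibria, Phys.\ Fluids 26 (1983) 496--499.

\bibitem[BKM]{BKM} J.W.~Burby, N.~Kallinikos, R.S.~MacKay, Some mathematics for quasi-symmetry, J.\ Math.\ Phys.\ 61 (2020) 093503; arXiv:1912.06468.

\bibitem[DZW]{DZW} X.~Dai, H.~Zhang, T.~Wu, Local nonlinear rigidity of quasi-axisymmetric magnetohydrostatic equilibria near a circular axis, arXiv:2612.03976.

\bibitem[Ga]{Ga} O.~Gabber, The integrability of the characteristic variety, Amer.\ J.\ Math.\ 103 (1981) 445--468.

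\bibitem[GB]{GB} D.A.~Garren, A.H.~Boozer, Existence of quasihelically symmetric stellarators, Phys.\ Fluids B 3 (1991) 2822--2834.

\bibitem[GLT]{GLT} J.~G\'omez-Serrano, L.~Liehr, M.A.~Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.

\bibitem[He]{He} C.C.~Hegna, Local three-dimensional magnetostatic equilibria, Phys.\ Plasmas 7 (2000) 3921--3928.

\bibitem[Jo]{Jo} J.~Johnson, K\"ahler differentials and differential algebra, Ann.\ of Math.\ 89 (1969) 92--98.

\bibitem[Ko]{Ko} E.R.~Kolchin, Differential algebra and algebraic groups (Academic Press, 1973).

\bibitem[La]{La} M.~Landreman, Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces, arXiv:2609.26742.

\bibitem[LP]{LP} M.~Landreman, E.~Paul, Magnetic fields with precise quasisymmetry for plasma confinement, Phys.\ Rev.\ Lett.\ 128 (2022) 035001.

\bibitem[Ma]{Ma} B.~Malgrange, La vari\'et\'e caract\'eristique d'un syst\`eme diff\'erentiel analytique, Ann.\ Inst.\ Fourier 50 (2000) 491--518.

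\bibitem[NZ]{NZ} J.~N\"uhrenberg, R.~Zille, Quasi-helically symmetric toroidal stellarators, Phys.\ Lett.\ A 129 (1988) 113--117.

\bibitem[PS]{PS} D.~Peralta-Salas, R.~Slobodeanu, A symmetry theorem for localizable steady solutions of the 3D Euler equations, arXiv:2606.13462.

\bibitem[PH]{PH} G.G.~Plunk, P.~Helander, Quasi-axisymmetric magnetic fields: weakly non-axisymmetric case in a vacuum, J.\ Plasma Phys.\ 84 (2018) 905840205.

\bibitem[Sc]{Sc} W.K.~Schief, Hidden integrability in ideal magnetohydrodynamics: the Pohlmeyer-Lund-Regge model, Phys.\ Plasmas 10 (2003) 2677--2685.

\bibitem[Se]{Se} W.~Sengupta et al., Periodic Korteweg-de Vries soliton potentials generate quasisymmetric magnetic field strength in a finite plasma-beta equilibrium, arXiv:2507.06480.

\end{thebibliography}

\end{document}
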